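# Small-amplitude shock profiles: stability without genuine nonlinearity, and stability and instability in several dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Plaza and Zumbrun proved one-dimensional spectral stability of weak viscous and relaxation shock profiles in a genuinely nonlinear field. We remove every hypothesis on the nonlinearity. All sufficiently small profiles in a simple characteristic field, sonic ones included, are spectrally stable, with a single smallness threshold. In several dimensions we prove spectral stability for general strictly parabolic systems and for symmetric systems with partial viscosity or relaxation, provided the field is extreme, genuinely nonlinear, and satisfies Métivier's convexity condition. Counterexamples show that none of these three conditions can be dropped.

## Section 1. Introduction

Our subject is the stability of nonconstant planar traveling waves

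$$U=\bar U(x_1-st),\qquad \bar U(\pm\infty)=U_\pm, \tag{1.1}$$

of small amplitude, for *viscous conservation laws*

$$G^0(U)_t+\sum_{j=1}^dG^j(U)_{x_j}=\sum_{j,k=1}^d(B^{jk}(U)U_{x_k})_{x_j} \tag{1.2}$$

and *relaxation systems*

$$G^0(U)_t+\sum_{j=1}^dG^j(U)_{x_j}=(0,q(U)). \tag{1.3}$$

In both cases $DG^0$ is invertible. In (1.2), $U=(U^I,U^{II})\in\mathbb R^{n-r}\times\mathbb R^r$ and $B^{jk}=\operatorname{diag}(0,b^{jk})$. We put $u=G^0(U)$ and call every state an equilibrium. In (1.3), $(u,v)=G^0(U)\in\mathbb R^n\times\mathbb R^r$, and the equilibria $q=0$ form a graph $v=v^*(u)$ on which $\operatorname{Re}\operatorname{spec}q_v<0$. In either case $f^j(u)$ denotes the first $n$ components of $G^j$ at equilibrium.

**Spectral stability.** Write $x=x_1-st$ and $\tilde x=(x_2,\dots,x_d)$.

**Definition 1.1.** A profile is *strongly spectrally stable* if the linearized equations have no solution $e^{\lambda t+i\xi\cdot\tilde x}V(x)$ with $0\ne V\in H^1(\mathbb R)$, $\operatorname{Re}\lambda\ge0$, $\xi\in\mathbb R^{d-1}$ and $\gamma:=(\lambda,\xi)\neq0$.

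**Earlier work.** For $d=1$ and a genuinely nonlinear field, stability of weak profiles goes back to Goodman [Go]. Plaza and Zumbrun [PZ, Theorems 3.1 and 4.1] treated general strictly parabolic and relaxation systems; see also [FS.1, HuZ, MZ.2, Bä].

Without genuine nonlinearity the scalar case is understood [Sat, MN], but the results we know for general systems require identity viscosity. Fries [Fr.1–2] used energy estimates, and Freistühler, Szmolyan and Wächtler [FSW] proved spectral stability near a simple inflection of the flux. The $L^1$ estimates of Bianchini and Bressan [BB] exclude exponential growth, again for identity viscosity.

For $d\ge2$, a theorem for symmetrizable strictly parabolic systems was announced without proof in [PZ, Theorem 5.2]. Freistühler and Szmolyan [FS.2] proved stability of extreme shocks for symmetric systems with Laplacian viscosity, under the convexity condition of Métivier's inviscid theory [Mé]. The $a$-contraction method gives nonlinear results for extreme, genuinely nonlinear fields of systems with a convex entropy and nondegenerate viscosity; see [KMV] and the multidimensional companion work described there.

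**Summary of the main results.** The standing hypotheses are listed in Section 2.1.

1. For $d=1$, *every sufficiently small profile in a simple characteristic field is strongly spectrally stable* (Theorem 3.1). This is the main theorem of [PZ] with genuine nonlinearity deleted and strict hyperbolicity weakened. It also covers partial viscosity. The flux may have infinitely many inflections, of any order.
2. For $d\ge2$, the same holds if the field is extreme, genuinely nonlinear and satisfies Métivier's condition (Theorem 4.1). No symmetrizability is needed in the strictly parabolic case.
3. If any one of these three conditions is dropped, arbitrarily weak Lax profiles can be unstable (Theorem 5.1). So the first result is false for $d=2$, and the statement announced in [PZ, Theorem 5.2] fails for intermediate fields.

We keep the noncharacteristic assumption of [PZ], so the characteristic relaxation systems of [MZ.2] are not covered.

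**The canonical models.** Without genuine nonlinearity there is no single limiting profile to perturb from. We instead compare each profile with its own scalar equation

$$w''-\alpha w'=\lambda w,\qquad \alpha=\phi'/\phi,\qquad \phi\sim|\bar U'|.$$

This equation is self-adjoint with the weight $1/\phi$, as in Sattinger's scalar theory [Sat]. The weight can vary enormously along the profile. Our main point is that, in suitable coordinates, every coupling to the other modes is controlled by $\int\phi$ and $|\lambda|$, whatever the shape of $\phi$.

In several dimensions the model becomes

$$w''-\alpha w'=\lambda w+k\omega,\qquad\omega'=w,\qquad k\sim|\xi|^2, \tag{1.4}$$

a linearized Khokhlov–Zabolotskaya–Kuznetsov equation [Ku]. A third-order reduced problem was anticipated in [PZ, Section 5]; see also [FS.2]. Equation (1.4) is stable when $\alpha'\le0$, but we show that it is unstable for certain other $\alpha$.

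**Plan of the paper.** Section 2 sets up a common ODE framework. Sections 3 and 4 prove stability in one and in several dimensions. Section 5 gives the counterexamples.

**Note.** The recent preprints [HX, NS] treat planar shocks of the compressible Navier–Stokes equations in the whole space. We claim no priority for that instance of Theorem 4.1.

## Section 2. The ODE framework

### 2.1. Hypotheses

Fix an equilibrium $U_0$, with conserved variable $u_0$, and a speed $s_0$. We assume:

**(H0)** $G^j,B^{jk},q\in C^2$ (regularity).

**(H1)** At $U_0$, the matrix $DG^1-s_0DG^0$ is invertible in case (1.3), and its $(I,I)$ block is invertible in case (1.2). The latter condition is void if $r=n$.

**(H2)** $s_0=a(u_0)$, where $a(u)$ is a simple eigenvalue of $Df^1(u)$.

**(H3)** At all equilibria near $U_0$, plane waves $e^{\lambda t+i\zeta\cdot(x_1,\tilde x)}$, $\zeta\in\mathbb R^d$, of the linearized system satisfy $\operatorname{Re}\lambda\le-\theta|\zeta|^2/(1+|\zeta|^2)$, with $\theta>0$ (stability of constant states).

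**(H4)** One of the following holds near $U_0$.

- **(P)** The system is (1.2), with $r=n$, $G^0=\mathrm{id}$ and $\operatorname{Re}\operatorname{spec}\sum\zeta_j\zeta_kB^{jk}>0$ for $\zeta\ne0$.
- **(R)** The system is (1.3), with $d=1$ and $G^0=\mathrm{id}$, and $DG^1$ has real semisimple eigenvalues of constant multiplicity.
- **(S)** The $DG^j$ are symmetric and $DG^0>0$. In case (1.2), $\operatorname{Re}\sum\zeta_j\zeta_kb^{jk}\ge\theta|\zeta|^2$. In case (1.3), $\mathcal Q:=D(0,q)$ is symmetric and nonpositive at equilibria.

When $d=1$, we also require in cases (P) and (R) that $Df^1$ have real semisimple eigenvalues of constant multiplicity.

Here $\operatorname{Re}M$ is the Hermitian part of a matrix $M$. Put $A=Df^1(u_0)-s_0$, and let $l_0,r_0$ be its left and right null vectors, with $l_0r_0=1$. Put $A_\xi=\sum_{j\ge2}\xi_jDf^j$.

A profile is *$\epsilon_0$-small* if $\sup|\bar U-U_0|+|s-s_0|\le\epsilon_0$. Constants are independent of the profile. The symbol $o(1)$ denotes a quantity that tends to zero uniformly with $\epsilon_0$ or, in low-frequency statements, with $\epsilon_0+|\gamma|$.

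We use standard facts on exponential dichotomies [Co, Pa]. They persist under uniformly small perturbations. If $M(x)$ has hyperbolic limits at $\pm\infty$, then $X'=MX$ has dichotomies on both half-lines, and $\partial_x-M:H^1\to L^2$ is Fredholm. Its index is zero if the two limits have equally many unstable eigenvalues.

### 2.2. Flux variables

As in [PZ], we use the flux as an unknown. Define $W=(m,Y)\in\mathbb R^n\times\mathbb R^r$ by

$$m=G^1-sG^0-\sum_kB^{1k}U_{x_k},\quad Y=U^{II}\quad\text{for (1.2)},\qquad W=G^1-sG^0\quad\text{for (1.3)}.$$

By (H1), $U$ is a function of $(W,s)$. In the moving frame both systems take the form

$$W_x=(0,h(W,s))+\text{terms containing $t$- or $\tilde x$-derivatives},$$

with no $x$-derivative on the right. Here $h=(b^{11})^{-1}(G^1-sG^0-m)^{II}$ for (1.2), where the equation for $Y_x$ is used to eliminate $Y_x$ from the transverse fluxes. For (1.3), $h=q$.

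The pair $(u,h)$ is a local coordinate system for $W$. The zero set of $h$ consists of the equilibria $W^*(u,s)=(f^1(u)-su,\,Y^*(u,s))$. A profile has $\bar m$ constant and $\bar Y'=h(\bar W,s)$.

Writing $W=(F,Y)$ for the perturbation, an eigenfunction gives a nonzero $H^1$ solution of

$$W'=\mathbb A(\bar W(x),s,\gamma)W. \tag{2.1}$$

The matrix $\mathbb A$ is polynomial in $\gamma$ and $C^1$ in its other arguments. Let $\mathbb A^*$ be its value at $W^*(u,s)$, and let a superscript $F$ denote the first $n$ rows. The conservation form gives

$$\mathbb A|_{\gamma=0}=\begin{pmatrix}0&0\\h_m&h_Y\end{pmatrix},\qquad \mathbb A^{*F}D_uW^*=-(\lambda+iA_\xi)+O(|\gamma|^2). \tag{2.2}$$

Imaginary eigenvalues of $\mathbb A^*$ correspond to plane waves. So by (H3),

$$\mathbb A^*\text{ is hyperbolic for }\operatorname{Re}\lambda\ge0,\ \gamma\ne0, \tag{2.3}$$

and for $\gamma=0$ its only imaginary eigenvalue is $0$. Write $H=h_Y$, and let $H_0$ be its value at the base point $(W^*(u_0,s_0),s_0)$.

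**Lemma 2.1.** *Zero is a simple eigenvalue of $H_0$, and its only imaginary one. At the base point, $D_uW^*r_0=(0,e_0)$ with $H_0e_0=0$. If $\tilde eH_0=0$ and $\tilde ee_0=1$, then*

$$\tilde eh_m=-l_0/\beta\quad\text{for some }\beta>0. \tag{2.4}$$

*The small eigenvalue of $H$ at $W^*(u,s)$ is $(a(u)-s)(1/\beta+o(1))$.*

**Proof.** The matrix $Dh$ is onto, and its kernel is the range of $D_uW^*$. So for small $(\mu,\gamma)$ the last $r$ rows of $(\mu-\mathbb A^*)W=0$ are solved by $W=Kv$, $v\in\mathbb C^n$, with $K=D_uW^*+O(|\mu|+|\gamma|)$. The first $n$ rows become $\mathcal Sv=0$, where

$$\mathcal S=\lambda+\mu(Df^1-s)+iA_\xi+O(|\mu|^2+|\gamma|^2). \tag{2.5}$$

This is a Schur complement, so $\det(\mu-\mathbb A^*)$ and $\det\mathcal S$ differ by a nonvanishing factor.

For $\gamma=0$ write $\mathcal S=\mu K^F=\mu(Df^1-s-\mu B_*+O(\mu^2))$, and put $\beta=l_0B_*r_0$ at the base point. There, for $\xi=0$, $\det\mathcal S$ has a root $\lambda=\beta\mu^2+O(\mu^3)$. Thus (H3) forces $\beta>0$.

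Up to a nonvanishing factor, $\det(\mu-H)$ equals $\det(Df^1-s-\mu B_*+O(\mu^2))$. This gives the simplicity and the last assertion.

The statement about $e_0$ follows from $Ar_0=0$ and $Dh\,D_uW^*=0$. The latter identity also gives $\tilde eh_mA=0$, so $\tilde eh_m=cl_0$ for some $c$. Multiply $\mu K^Y=Dh\,K$ by $\tilde e$ on the left and $r_0$ on the right. The terms of order $\mu$ give $1=-c\beta$. ∎

### 2.3. Reduction of the flow, and the profile

The next lemma is a version of the reduction lemma of [MZ.1] and [PZ, Proposition 2.6].

**Lemma 2.2.** *Let $J$ be nilpotent and $H_\perp$ hyperbolic, and let $\sup|\Theta|$ be small. Then the system*

$$(X,y)'=\big(\operatorname{diag}(J,H_\perp)+\Theta(x)\big)(X,y)$$

*has an invariant graph $y=\Phi(x)X$, with $|\Phi|\le C\sup|\Theta|$, which contains every bounded solution. If $\Theta\to\Theta_\pm$, then $\Phi\to\Phi_\pm$, whose graph is the spectral subspace for the small eigenvalues. If $|\Theta-\Theta_+|\le\delta e^{-\theta x}$ on $\mathbb R$, with $\theta$ small, then $|\Phi-\Phi_+|\le C\delta e^{-\theta x}$.*

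**Proof.** Invariance means

$$\Phi'=H_\perp\Phi-\Phi J+\Theta_{21}+\Theta_{22}\Phi-\Phi\Theta_{11}-\Phi\Theta_{12}\Phi.$$

The map $\Phi\mapsto H_\perp\Phi-\Phi J$ is hyperbolic, so it has an exponentially decaying Green kernel. Contraction gives $\Phi$, and the same kernel estimates $\Phi-\Phi_\pm$. Finally, $y-\Phi X$ solves a linear equation with coefficient close to $H_\perp$, so it vanishes if it is bounded. ∎

**Lemma 2.3.** *For a small profile, $\bar Y'=\pm\phi(x)e(x)$, where $\phi>0$, $\tilde ee=1$ and $e=e_0+o(1)$. Moreover*

$$\alpha:=\phi'/\phi=\tilde eHe=o(1),\qquad \epsilon:=\int\phi\,dx=o(1),$$

$$|\bar W'|+|\bar u'|+|\bar W-W^*(\bar u,s)|\le C\phi. \tag{2.6}$$

*Both $e$ and $\alpha$ have limits at $\pm\infty$. The limits $\alpha_\pm$ are the small eigenvalues of $H(\pm\infty)$, and $\alpha_-\ge0\ge\alpha_+$.*

**Proof.** Apply Lemma 2.2 to the nonzero bounded solution $\bar Y'$ of $Y'=H(x)Y$. Since $\phi$ has one sign, $\epsilon=|\tilde e(Y_+-Y_-)|$. Since $(u,h)$ are coordinates, $|\bar W-W^*(\bar u,s)|\le C|h(\bar W,s)|\le C\phi$. The signs of $\alpha_\pm$ follow from $\phi(\pm\infty)=0$. ∎

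### 2.4. Reduction to small frequency

**Proposition 2.4.** *Given $\delta>0$, if $\epsilon_0$ is small there is no eigenfunction with $\operatorname{Re}\lambda\ge0$ and $|\gamma|\ge\delta$.*

**Proof.** On a compact range $\delta\le|\gamma|\le R$, (2.1) is a uniformly small perturbation of a constant hyperbolic system, by (2.3). It remains to exclude $|\gamma|\ge R$ for one fixed $R$.

Let $\nabla=(\partial_x,i\xi)$, let $\mathcal A^1=DG^1-sDG^0$, and let $\mathcal A^j=DG^j$ for $j\ne1$. The eigenvalue equation is

$$\lambda\mathcal A^0V+\sum_j\nabla_j(\mathcal A^jV)=\sum_j\nabla_j\Big(\sum_kB^{jk}\nabla_kV+C^jV\Big)\quad\text{or}\quad=\mathcal QV, \tag{2.7}$$

where $C^jV=(DB^{j1}V)\bar U'=o(1)V$. All coefficients are within $o(1)$ of their base values, and $(\mathcal A^1)'=o(1)$. Norms in this proof are $L^2$ norms.

*Case (P).* At the base point, $|(\lambda+\sum\zeta_j\zeta_kB^{jk})^{-1}|\le C(|\lambda|+|\zeta|^2)^{-1}$. Plancherel's theorem gives

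$$|\lambda|^{1/2}\|V\|+\|\nabla V\|\le o(1)\|\nabla V\|+C\|V\|.$$

So $V=0$ for large $|\gamma|$.

*Case (R).* Diagonalizing $\mathcal A^1$ turns (2.1) into $W'=(-\lambda\mathcal D(x)+\mathcal C+o(1))W$. Here $\mathcal C$ is constant and $\mathcal D=\operatorname{diag}(d_j(x)I)$, with the $d_j$ real, distinct and nonzero. A constant change of variables $I+O(1/\lambda)$ removes the off-diagonal blocks of $\mathcal C$, up to errors $o(1)+O(1/|\lambda|)$.

Letting $|\zeta|\to\infty$ in (H3) gives $\operatorname{Re}\operatorname{spec}(\mathcal C_{jj}/d_j)<0$. Choose $S_j>0$ with $\operatorname{Re}(S_j\mathcal C_{jj}/d_j)<0$. For large $|\lambda|$, the form $\sum_j\operatorname{sgn}(d_j)\langle S_jW_j,W_j\rangle$ is strictly decreasing along nonzero solutions. It therefore cannot vanish at both ends.

*Case (S).* Put $P=\operatorname{diag}(0,I_r)$ and $\mathcal N=\|\nabla PV\|$ for (1.2). Put $P=\mathcal Q(U_0)$ and $\mathcal N=\|PV\|$ for (1.3). Pairing (2.7) with $V$ and taking real parts gives $\mathcal N\le o(1)\|V\|$.

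At the base point we have, for all $(\lambda,\zeta)\in\mathbb C\times\mathbb R^d$,

$$(|\lambda|+|\zeta|)|V|\le C\Big|\Big(\lambda\mathcal A^0+i\sum\zeta_j\mathcal A^j\Big)V\Big|+C|\zeta||PV|.$$

Indeed, a nontrivial zero of the right side would be an undamped plane wave with $\zeta\ne0$, contrary to (H3). The inequality follows by homogeneity and compactness.

Apply it to the Fourier transform of $V$, divide by $|\lambda|+|\zeta|$, and use (2.7). For $|\gamma|\ge1$ we obtain $\|V\|\le o(1)\|V\|+C\mathcal N$. Hence $V=0$. ∎

## Section 3. One-dimensional stability for arbitrary nonlinearity

**Theorem 3.1.** *Let $d=1$ and assume (H0)–(H4). There is $\epsilon_0>0$ such that every $\epsilon_0$-small profile is strongly spectrally stable.*

By Proposition 2.4 we need only consider small $\lambda\ne0$ with $\operatorname{Re}\lambda\ge0$.

### 3.1. Slow transverse modes

Let $a_j$ run over the distinct nonzero eigenvalues of $A$. Let $R_j(u)$ be a $C^1$ basis of the corresponding invariant subspace of $Df^1(u)$.

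**Lemma 3.2.** *There are matrices $K_j,M_j$, analytic in $\lambda$ near $0$ and $C^1$ in $(u,s)$, such that*

$$\mathbb A^*K_j=K_jM_j,\qquad K_j=D_uW^*R_j+O(\lambda).$$

*There are also Hermitian matrices $\Sigma_j(u,s,\lambda)$, uniformly $C^1$ in $u$ and uniformly definite with the sign of $a_j$, such that $\operatorname{Re}(\Sigma_jM_j)\le0$ for $\operatorname{Re}\lambda\ge0$.*

**Proof.** Let $\nu$ lie on a small fixed circle about $-1/a_j$. By (2.5) and the Schur complement formula,

$$\lambda(\lambda\nu-\mathbb A^*)^{-1}=D_uW^*\big(I+\nu(Df^1-s)\big)^{-1}(I_n,0)+O(\lambda),$$

analytically at $\lambda=0$. So the Riesz projection $\Pi_j$ of $\mathbb A^*/\lambda$ for this circle extends analytically to $\lambda=0$, as does $\mathbb A^*\Pi_j/\lambda$. Take $K_j=\Pi_jD_uW^*R_j$. Then $M_j=-\lambda A_j^{-1}+O(\lambda^2)$, where $A_j$ represents $Df^1-s$ in the basis $R_j$.

In cases (P) and (R), $A_j$ is a real scalar, and $M_j=-\lambda/A_j+\lambda^2(N_j+o(1))$ with $N_j$ constant. Each eigenvalue $c$ of $N_j$ gives plane waves with

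$$\lambda=-ia_j\zeta-a_j^3c\,\zeta^2+o(\zeta^2).$$

So (H3) gives $\operatorname{Re}\operatorname{spec}(a_jN_j)>0$. Choose $S_j>0$ with $\operatorname{Re}(a_jS_jN_j)>0$, and put $\Sigma_j=a_jS_j$. Since $\lambda^2=-|\lambda|^2+2\lambda\operatorname{Re}\lambda$, we get $\operatorname{Re}(\Sigma_jM_j)\le-\theta(\operatorname{Re}\lambda+|\lambda|^2)$.

In case (S), let $V$ be the constant-coefficient solution corresponding to $W=K_je^{M_jx}\rho$. Define $\langle\Sigma_j\rho,\rho\rangle$ to be the value at $x=0$ of

$$\langle\mathcal A^1V,V\rangle-2\operatorname{Re}\langle B^{11}V',V\rangle,$$

with $B^{11}=0$ for (1.3). By (2.7) this energy flux is nonincreasing in $x$, so $\operatorname{Re}(\Sigma_jM_j)\le0$.

It remains to check definiteness. On the tangent space to the equilibria, the form $\mathcal A^1$ represents $Df^1-s$ with respect to the inner product $\mathcal A^0$. This is immediate for (1.2). For (1.3) it holds because $\ker\mathcal Q$ is orthogonal to $\operatorname{range}\mathcal Q=\{0\}\times\mathbb R^r$. Hence $A$ is semisimple with real eigenvalues. At the base point with $\lambda=0$, the flux equals $a_j\langle\mathcal A^0V,V\rangle$, which is definite. ∎

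### 3.2. The reduced eigenvalue equations

Following Goodman [Go], pass to the integrated variable $w=-F/\lambda$. By (2.2) and Lemma 2.1,

$$\begin{pmatrix}w\\Y\end{pmatrix}'=\mathbb B\begin{pmatrix}w\\Y\end{pmatrix},\qquad \mathbb B=\begin{pmatrix}O(\lambda)&E+O(\lambda)\\-\lambda h_m+O(\lambda^2)&H+O(\lambda)\end{pmatrix},$$

where $Ee_0=r_0+o(1)$.

Let $\mathbb B^*$ be the same matrix at $W^*(\bar u(x),s)$. Let $\mathcal R$ have the block columns $(K_j^F,-\lambda K_j^Y)$, and let $M=\operatorname{diag}M_j$, both evaluated at $\bar u(x)$. Then $\mathbb B^*\mathcal R=\mathcal RM$. The $Y$-rows of $\mathcal R$ are $O(\lambda)$, and its $w$-rows are within $o(1)$ of a basis of $\ker l_0$. So the substitution

$$(w,Y)=\mathcal R\rho+(\eta r_0,\tilde Y),\qquad\tilde Y=ze(x)+y,\quad\tilde ey=0,$$

is uniformly invertible. It gives

$$\mathcal R(\rho'-M\rho)+(\eta'r_0,\tilde Y')=\mathbb B(\eta r_0,\tilde Y)+\big[(\mathbb B-\mathbb B^*)\mathcal R-\mathcal R'\big]\rho.$$

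By (2.6) the bracket is $O(\phi)$. Its $Y$-rows are $O(\lambda\phi)$, because the lower left block of $\mathbb B$ and the $Y$-rows of $\mathcal R$ vanish identically at $\lambda=0$.

Solve the $w$-rows for $\eta'$ and $\rho'-M\rho$, and insert the result in the $Y$-rows. Using (2.4), $\tilde eH=o(1)$, and the exact identity $e'=He-\alpha e$, we obtain

$$\begin{aligned}
\eta'&=(1+o(1))z+O(1)y+O(\lambda)\eta+O(\phi)\rho,\\
z'&=\alpha z+\lambda(\beta^{-1}+o(1))\eta+o(1)y+O(\lambda)z+O(\lambda\phi)\rho,\\
y'&=(H_\perp+o(1))y+O(\lambda)(\eta,z)+O(\lambda\phi)\rho,\\
\rho'&=M\rho+O(1)(z,y)+O(\lambda)\eta+O(\phi)\rho.
\end{aligned} \tag{3.1}$$

Here $H_\perp=H_0|_{\ker\tilde e}$ is hyperbolic.

**Lemma 3.3.** *For an $H^1$ solution of (3.1), $\phi^{-1/2}(\eta,z,y)\in H^1(\mathbb R)$.*

**Proof.** We treat $+\infty$; the other end is the same. Since $\rho$ is bounded, $X=(\eta,z,y)$ solves $X'=\mathcal C(x)X+O(\phi)$. The limit $\mathcal C_+$ represents $\mathbb B(+\infty)$ modulo the range of $\mathcal R$, so it is hyperbolic by (2.3).

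We claim that $\mathcal C_+$ has no eigenvalue in the strip $\alpha_+/2\le\operatorname{Re}\mu\le0$. For such an eigenvalue, the third line of (3.1) gives $y=O(\lambda)(\eta,z)$. The first two lines then give

$$(\mu+O(\lambda))(\mu-\alpha_++O(\lambda))=\lambda(\beta^{-1}+o(1)).$$

So $\mu=o(1)$, and

$$\mu(\mu-\alpha_+)=\lambda(\beta^{-1}+o(1)). \tag{3.2}$$

On the line $\operatorname{Re}\mu=\alpha_+/2$ the left side is real and nonpositive, so (3.2) fails there. Thus neither edge of the strip carries an eigenvalue. The number of eigenvalues in the strip is therefore constant as $\lambda$ ranges over a small punctured half-disc. For real $\lambda>0$ this number is zero, since the left side of (3.2) has nonpositive real part throughout the strip. This proves the claim.

It follows that $\mathcal C$ and $\mathcal C-\alpha/2$ have dichotomies on $[0,\infty)$ with the same stable dimension. The second is the coefficient matrix for $\phi^{-1/2}X$. As $\phi$ is bounded, a dimension count shows that every decaying homogeneous solution lies in $\phi^{1/2}H^1$. The forcing for $\phi^{-1/2}X$ is $O(\phi^{1/2})\in L^2$, so there is also a particular solution in $\phi^{1/2}H^1$. It differs from $X$ by a decaying homogeneous solution. ∎

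The lemma includes the sonic cases $\alpha_\pm=0$.

### 3.3. Proof of Theorem 3.1

For the rest of this section put

$$\|g\|^2=\int\frac{|g|^2}{\phi}\,dx,\qquad \mathcal E^2=\|z\|^2+|\lambda|\,\|\eta\|^2.$$

By Lemma 3.3, $\mathcal E$ and $\|y\|$ are finite. Whatever the shape of $\phi$,

$$\int|g|\,dx\le\epsilon^{1/2}\|g\|,\qquad\|\phi\rho\|\le\epsilon^{1/2}\sup|\rho|. \tag{3.3}$$

*Fast modes.* Since $\alpha=o(1)$, the coefficient matrix for $\phi^{-1/2}y$ is still $H_\perp+o(1)$. Hence

$$\|y\|\le C|\lambda|\big(\|\eta\|+\|z\|+\|\phi\rho\|\big). \tag{3.4}$$

*Slow transverse modes.* By Lemma 3.2 and $\Sigma_j'=O(\phi)$,

$$\langle\Sigma_j\rho_j,\rho_j\rangle'\le C|\rho|\big(|z|+|y|+|\lambda\eta|+\phi|\rho|\big).$$

Integrate over $(-\infty,x)$ if $a_j>0$, and over $(x,\infty)$ if $a_j<0$. With (3.3), this gives

$$\sup|\rho|\le C\epsilon^{1/2}\big(\|z\|+\|y\|+|\lambda|\|\eta\|\big)+C\epsilon\sup|\rho|.$$

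Combining this with (3.3) and (3.4), and absorbing small terms, we get

$$\sup|\rho|\le C\epsilon^{1/2}\mathcal E,\qquad\|\phi\rho\|\le C\epsilon\,\mathcal E,\qquad\|y\|\le C|\lambda|^{1/2}\mathcal E. \tag{3.5}$$

*Principal mode.* Integrate the identity

$$\big(\bar\eta z/\phi\big)'=\big(\bar\eta'z+\bar\eta(z'-\alpha z)\big)/\phi,$$

in which the bar denotes complex conjugation. The boundary terms vanish by Lemma 3.3. By (3.1),

$$\begin{aligned}\Big|\|z\|^2+\frac\lambda\beta\|\eta\|^2\Big|\le{}& o(1)\mathcal E^2+C\|z\|\big(\|y\|+|\lambda|\|\eta\|+\|\phi\rho\|\big)\\&+\|\eta\|\big(o(1)\|y\|+C|\lambda|\|\phi\rho\|\big).\end{aligned}$$

By (3.5) the right side is $o(1)\mathcal E^2$. Since $\operatorname{Re}\lambda\ge0$, the left side is at least $\theta\mathcal E^2$. So $\mathcal E=0$, and (3.5) gives $\rho=y=0$. ∎

**Remark 3.4.** For a Lax shock, Lemmas 2.2 and 2.3 also show that the connection is transverse and that $u_+-u_-=\pm\epsilon(r_0+o(1))$. These are the remaining ingredients of the Evans function criterion of [ZH, MZ.1]. Nonlinear orbital stability therefore follows whenever the structural and regularity hypotheses of those papers hold.

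## Section 4. Multidimensional stability

Let $d\ge2$ and $\Pi=I-r_0l_0$, and let $A^{-1}$ denote the inverse of $A$ on the range of $\Pi$. We add three assumptions at $u_0$:

**(E)** The nonzero eigenvalues of $A$ are positive (extreme field).

**(G)** $\nabla a\cdot r_0\ne0$ (genuine nonlinearity).

**(M)** $k(\xi):=l_0A_\xi A^{-1}\Pi A_\xi r_0>0$ for $\xi\ne0$ (Métivier's condition).

The form $-k(\xi)$ is the quadratic term in the expansion of the principal eigenvalue of $A+A_\xi$. The fastest field reduces to (E) by reflecting $x_1$.

**Theorem 4.1.** *Assume (H0)–(H4), (E), (G) and (M). There is $\epsilon_0>0$ such that every $\epsilon_0$-small profile is strongly spectrally stable.*

Suppose not. Then there is a sequence of profiles with $\epsilon_0\to0$, carrying eigenfunctions with $\operatorname{Re}\lambda\ge0$ and $\gamma\neq0$. By Proposition 2.4, $\gamma\to0$. We suppress the index and pass to subsequences freely.

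For each profile we apply Section 2 with $(u_-,a(u_-))$ as the base point. The objects $A,A_\xi,r_0,l_0,e_0,\tilde e,\beta$ then converge along the sequence, and all constants remain uniform. We normalize $r_0$ by $\nabla a\cdot r_0=2\beta$.

### 4.1. The profile

The following Burgers approximation is essentially that of Majda and Pego [MP].

**Lemma 4.2.** *We have $|s-a(u_-)|\le C\epsilon$ and $\alpha=\tilde eHe_0+O(\epsilon^2)$. After a translation,*

$$\alpha=-\epsilon\tanh(\epsilon x/2)+o(\epsilon),\qquad|\bar W-W_\pm|\le C\epsilon\min(1,e^{\mp\epsilon x/2}). \tag{4.1}$$

*In particular, $a(u_+)<s<a(u_-)$.*

**Proof.** Lemmas 2.1 and 2.3 give $a(u_+)\le s\le a(u_-)$. So the profile and its speed are within $C\epsilon$ of the base point. Thus $\tilde eH$ and $e-e_0$ are $O(\epsilon)$, which proves the first two claims.

Differentiating the last assertion of Lemma 2.1 along $r_0$ gives $\tilde eh_{YY}(e_0,e_0)=2$. Put $\vartheta=\int_{-\infty}^x\phi$. Then

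$$d\phi/d\vartheta=\alpha=\alpha_-\pm2\vartheta+o(\epsilon).$$

Now $\phi$ vanishes at $\vartheta=0$ and $\vartheta=\epsilon$, and $\alpha_-\ge0$. Hence $\alpha=\epsilon-2\vartheta+o(\epsilon)$. Integrating from the nearer endpoint gives $\vartheta'=\phi=\vartheta(\epsilon-\vartheta)(1+o(1))$, and (4.1) follows. ∎

### 4.2. The normal form

By (2.4) we can solve $H_0Y_1=e_0+\beta h_mr_0$. Introduce constant coordinates by

$$W=D_uW^*(zr_0+\rho)+p\,(-\beta r_0,Y_1)+(0,y),\qquad l_0\rho=0,\quad\tilde ey=0.$$

Then $F=A\rho-\beta pr_0$, and $z-\tilde eY$ is a linear function of $F$. At the base point with $\gamma=0$, the system (2.1) reads

$$z'=p,\qquad p'=0,\qquad\rho'=0,\qquad y'=H_\perp y.$$

Define

$$\nu=\lambda+il_0A_\xi r_0,\qquad\kappa=\max\big(\epsilon,|\nu|^{1/2},|\xi|^{2/3}\big),\qquad\sigma=\max\big(|\nu|\kappa^{-2},|\xi|\kappa^{-3/2}\big).$$

Then $\kappa\to0$, $0<\sigma\le1$ and $|\gamma|\le C\sigma\kappa^{3/2}$. If $\sigma<1$, then $\kappa=\epsilon$.

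By Lemma 2.2 the eigenfunction satisfies $y=\Phi(x)(z,p,\rho)$ with $\Phi=O(\kappa)$. By (2.2),

$$F'=-(\lambda+iA_\xi)(zr_0+\rho)+O(|\gamma|)p+O(\kappa|\gamma|)(z,\rho).$$

Applying $l_0$ and $\Pi$ to this equation, and $\tilde e$ to the equation for $Y$, we get

$$\begin{aligned}
z'&=\alpha z+p+O(\kappa^{3/2})z+O(\kappa)(p,\rho),\\
\beta p'&=\nu z+il_0A_\xi\rho+O(\kappa|\gamma|)(z,\rho)+O(|\gamma|)p,\\
\rho'&=-iA^{-1}\Pi A_\xi r_0\,z+O(\kappa|\gamma|)z+O(|\gamma|)(p,\rho).
\end{aligned} \tag{4.2}$$

Now rescale, using $t$ for the new spatial variable and a dot for $d/dt$:

$$t=\kappa x,\qquad Z=\Big(z,\frac p{\sigma\kappa},\frac\rho{\sigma\kappa^{1/2}}\Big)=(z,\hat p,\hat\rho),\qquad\hat\nu=\frac\nu{\sigma\kappa^2},\qquad\hat\xi=\frac\xi{\sigma\kappa^{3/2}}.$$

Thus $\max(|\hat\nu|,|\hat\xi|)=1$ and $\operatorname{Re}\hat\nu\ge0$. Put $c=A^{-1}\Pi A_{\hat\xi}r_0$ and $\tilde c=l_0A_{\hat\xi}\Pi$, so that $\tilde cc=k(\hat\xi)=:k$. Then (4.2) becomes $\dot Z=\mathbb MZ$, with

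$$\mathbb M=\begin{pmatrix}\alpha/\kappa&\sigma&0\\\hat\nu/\beta&0&i\sigma\tilde c/\beta\\-ic&0&0\end{pmatrix}+O(\kappa^{1/2})\operatorname{diag}(1,\sigma,\sigma I). \tag{4.3}$$

By (4.1) and Lemma 2.2, the first row of (4.2) approaches its limit at $+\infty$ at the rate $O(\epsilon e^{-\epsilon x/2})$. The other rows carry an additional factor $|\gamma|$. Hence

$$|\mathbb M(t)-\mathbb M_+|\le Ce^{-t/2}\quad\text{for }t\ge0,\ \text{ if }\kappa=\epsilon. \tag{4.4}$$

**Lemma 4.3.** *Each limit $\mathbb M_\pm$ is hyperbolic and has exactly one unstable eigenvalue $\mu_\pm$, counted with multiplicity.*

**Proof.** Up to the factor $\kappa$, the eigenvalues are the $n+1$ small eigenvalues of $\mathbb A(\pm\infty)$. By (2.3) and connectedness, we may count them at $\xi=0$ and $\lambda\to0^+$. One is near $\alpha_\pm$. By (2.5) the others are $-\lambda/b+o(\lambda)$, where $b$ runs over the eigenvalues of $Df^1(u_\pm)-s$.

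At $-\infty$, only the eigenvalue near $\alpha_-$ is unstable. At $+\infty$, only the one with $b=a(u_+)-s$ is. ∎

We may assume that $\sigma$, $\hat\nu$, $\hat\xi$ and $\epsilon/\kappa$ converge, the last to some $\delta\in[0,1]$. Then $\mathbb M$ converges uniformly to a matrix $\mathbb M^0$. It is the first term of (4.3), with limiting parameters and with upper left entry

$$\hat\alpha(t)=-\delta\tanh(\delta t/2).$$

### 4.3. Region I: $\lim\sigma>0$

In this subsection the parameters denote their limits. For a solution of $\dot Z=\mathbb M^0Z$, define

$$w=i\tilde c\hat\rho/k,\qquad\omega=(\beta\hat p-\hat\nu w)/(\sigma k)\qquad\text{if }\hat\xi\ne0.$$

This is possible by (M). If $\hat\xi=0$, define $w=\beta\hat p/\hat\nu$ and omit $\omega$. In both cases $\dot w=z$ and

$$\beta(\ddot w-\hat\alpha\dot w)=\sigma\hat\nu w+\sigma^2k\omega,\qquad\dot\omega=w. \tag{4.5}$$

The characteristic roots of (4.5) at $\pm\infty$ are nonzero and satisfy

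$$\beta\mu(\mu-\hat\alpha_\pm)=\sigma\hat\nu+\sigma^2k/\mu.$$

Taking real parts shows that none is imaginary. Increasing $\operatorname{Re}\hat\nu$ to $+\infty$ then shows that at least one is unstable. The other eigenvalues of $\mathbb M^0_\pm$ are zero. Fix $\theta>0$ smaller than all the positive real parts.

The operator $\partial_t-\mathbb M^0+\theta:H^1\to L^2$ is Fredholm. We claim that it is injective. Let $\dot Z=\mathbb M^0Z$ with $e^{-\theta t}Z\in H^1$. By the choice of $\theta$, the corresponding solution of (4.5) decays exponentially at both ends. Multiply (4.5) by $\bar w$ and integrate. Since $\operatorname{Re}\int\omega\bar w=0$,

$$\beta\int|\dot w|^2-\frac\beta2\int\dot{\hat\alpha}\,|w|^2+\sigma\operatorname{Re}\hat\nu\int|w|^2=0.$$

As $\dot{\hat\alpha}\le0$, we get $w=0$, hence $z=\hat p=0$. Then $\hat\rho$ is constant and vanishes at $-\infty$. This proves the claim.

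The operator is therefore bounded below, and so is $\partial_t-\mathbb M+\theta$ far along the sequence. On the other hand, by Lemma 4.3, $\mu_-$ converges to an unstable eigenvalue of $\mathbb M^0_-$. So $\operatorname{Re}\mu_->\theta$ eventually, and the eigenfunction satisfies $e^{-\theta t}Z\in H^1$. This is a contradiction.

### 4.4. Region II: $\sigma\to0$

Now $\kappa=\epsilon$ and $\hat\alpha=-\tanh(t/2)$. Write $Z=(z,X)$ with $X=(\hat p,\hat\rho)$. With limiting parameters, put

$$N=\begin{pmatrix}\hat\nu/\beta&i\tilde c/\beta\\-ic&0\end{pmatrix},\qquad g=N\begin{pmatrix}1\\0\end{pmatrix}.$$

The limiting system is $\dot z=\hat\alpha z$, $\dot X=gz$.

*Passage through the layer.* The eigenvalues of $\mathbb M^0_-$ are $1$, which is simple, and $0$. So $\mu_-\to1$. By persistence of the dichotomy of $\mathbb M^0-\frac12$ on $t\le0$, the suitably normalized eigenfunctions converge locally uniformly to

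$$Z^0(t)=\Big(\operatorname{sech}^2\frac t2,\ g\int_{-\infty}^t\operatorname{sech}^2\frac{t'}2\,dt'\Big),\qquad Z^0(+\infty)=(0,4g).$$

The limiting evolution is uniformly bounded forward on $t\ge0$. Gronwall's inequality therefore gives $|Z(t)|\le Ce^{t/4}$ there.

Let $L=(L_z,L_X)$ be a unit left eigenvector of $\mathbb M_+$ for $\mu_+$. We may assume $L\to L^0$. Since $Z$ decays at $+\infty$, (4.4) gives

$$LZ(T)=-\int_T^\infty e^{\mu_+(T-t)}L(\mathbb M-\mathbb M_+)Z\,dt=O(e^{-T/4}).$$

Pass to the limit along the sequence, and then let $T\to\infty$. We obtain

$$L^0_X\,g=0. \tag{4.6}$$

*The unstable eigenvalue.* By (4.3), for bounded $m\in\mathbb C$,

$$\sigma^{-n}\det(\sigma m-\mathbb M_+)\to\det(m-N)=m^{n-2}\big(m^2-\hat\nu m/\beta-k/\beta\big).$$

The remaining eigenvalue of $\mathbb M_+$ tends to $-1$. So we may assume that $\mu_+/\sigma$ tends to an eigenvalue $m_+$ of $N$.

We claim that $m_+\ne0$. Replace $\lambda$ by $\lambda+\tau\sigma\kappa^2$, with $0\le\tau\le1$, keeping $\sigma$ and $\kappa$ fixed. Both (4.3) and Lemma 4.3 remain valid, with $\hat\nu+\tau$ in place of $\hat\nu$.

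The nonzero eigenvalues of $N(\tau)$ stay uniformly away from $0$. If $k>0$, they are bounded and their product is $-k/\beta$. If $k=0$, then $|\hat\nu+\tau|\ge1$. At $\tau=1$, one of them has positive real part, so it is the limit of $\mu_+(1)/\sigma$. The continuous path $\mu_+(\tau)/\sigma$ stays within $o(1)$ of $\operatorname{spec}N(\tau)$, so it cannot reach a small neighborhood of $0$. This proves the claim.

*The left eigenvector.* The first column of $L\mathbb M_+=\mu_+L$ gives $L^0_z=L^0_Xg$ in the limit. Thus $L^0_z=0$ by (4.6). The other two columns, divided by $\sigma$, give

$$m_+L^0_{\hat p}=L^0_z,\qquad m_+L^0_{\hat\rho}=iL^0_{\hat p}\,\tilde c/\beta.$$

Since $m_+\ne0$, we get $L^0=0$, contradicting $|L^0|=1$. This completes the proof of Theorem 4.1. ∎

**Remark 4.4.** The compressible Navier–Stokes equations, with positive viscosities and heat conductivity and a thermodynamically stable equation of state, satisfy (S) in entropy variables [KS]. They satisfy (H3), and their acoustic fields satisfy (H1), (H2), (E) and (M), up to reflection. So weak shocks are one-dimensionally spectrally stable for every such smooth equation of state, convex or not. They are multidimensionally spectrally stable wherever (G) holds.

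## Section 5. Multidimensional instability

All our examples have the form

$$U_t+(\nabla\Psi^1(U))_{x_1}+(\nabla\Psi^2(U))_{x_2}=\Delta U,\qquad\Psi^j\in C^\infty, \tag{5.1}$$

with $U_0=0$ and $s_0=0$. Such systems satisfy (H0), (H1), (H3) and (S).

**Theorem 5.1.** *For each of the conditions (G), (M), (E), there is a system (5.1) that satisfies (H2) and the other two conditions, and has the following property. For every $\epsilon_0>0$, some $\epsilon_0$-small Lax profile has an eigenvalue with $\operatorname{Re}\lambda>0$.*

We use a simple case of the operator Rouché theorem of [GS].

**Lemma 5.2.** *Let $\mathcal L_\delta(\Lambda)\to\mathcal L_0(\Lambda)$ be analytic families of bounded operators, converging in norm uniformly on a closed disc. Suppose that $\mathcal L_0$ is Fredholm of index zero, and is invertible on the boundary but not at the center. Then, for small $\delta$, $\mathcal L_\delta$ has a nontrivial kernel somewhere in the disc.*

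**Proof.** Otherwise the inverses $\mathcal L_\delta^{-1}$ are analytic along a sequence $\delta\to0$. They are uniformly bounded on the boundary, hence at the center. Then $\mathcal L_0$ is invertible there. ∎

### 5.1. Failure of (G)

Consider

$$u_t+f(u)_{x_1}+v_{x_2}=\Delta u,\qquad v_t+v_{x_1}+u_{x_2}=\Delta v. \tag{5.2}$$

If $f'(0)=0$, then (H2), (E) and (M) hold, with $k(\xi)=\xi^2$. We first destabilize the model (1.4).

**Lemma 5.3.** *There are $\tau>0$ and a smooth $\phi>0$, with $\phi'/\phi=\mp1$ near $\pm\infty$, such that (1.4) with $k=\tau$ has an isolated eigenvalue $\lambda=\tau\Lambda$ with $\operatorname{Re}\Lambda>0$.*

**Proof.** With $\chi=w'/\phi$, equation (1.4) reads

$$\omega'=w,\qquad w'=\phi\chi,\qquad\chi'=\frac\tau\phi(\Lambda w+\omega). \tag{5.3}$$

This system makes sense for discontinuous $\phi$. Take $\phi=\tau e^x$ for $x<0$ and $\phi=e^{L-x}$ for $x>L$. Let $T(\Lambda)$ be the transfer matrix across $[0,L]$.

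The characteristic equations at $\pm\infty$ are $\mu^2(\mu\pm1)=\tau(\Lambda\mu+1)$. For bounded $\Lambda$ and small $\tau$, each has one unstable and two stable roots when $\operatorname{Re}\Lambda>0$. Indeed, no root is imaginary, and the count may be made at large real $\Lambda$. The unstable roots satisfy $\mu_-\to1$ and $\mu_+\sim\tau^{1/2}$ as $\tau\to0$. The eigenvalues are therefore the zeros of the Evans function

$$D(\Lambda)=\big(\tau/\mu_+,\ 1+\mu_+,\ 1\big)\,T(\Lambda)\,\big(\tau/\mu_-^2,\ \tau/\mu_-,\ 1\big)^t.$$

The row and the column tend to $(0,1,1)$ and $(0,0,1)^t$ as $\tau\to0$.

Take $\phi$ piecewise constant on $[0,L]$. As $\tau\to0$, the transfer matrices of the following three kinds of interval converge to shears, for any fixed $c>0$.

| Shear | Length | Value of $\phi$ | Limiting action |
|---|---|---|---|
| $S_1(c)$ | $c$ | $\tau^{1/2}$ | $\omega\mapsto\omega+cw$ |
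| $S_2(c)$ | $c\tau$ | $\tau^{-1}$ | $w\mapsto w+c\chi$ |
| $S_3(c)$ | $c\tau$ | $\tau^2$ | $\chi\mapsto\chi+c(\Lambda w+\omega)$ |

Let $R$ be large, and start from $(\omega,w,\chi)=(0,0,1)$. Apply the following shears in order.

1. Apply $S_2(1/R)$ and $S_1(R)$. This gives $(1,1/R,1)$.
2. For $j=1,2,3$, apply $S_3(R^j)$ and then $S_2(R^{-j})$. Each pair adds $\Lambda w+1+O(1/R)$ to $w$. At the end, $\omega=1$, $w=3+3\Lambda+\Lambda^2+O(1/R)$ and $\chi=O(R^3)$.
3. Apply $S_3(R^4)$. This gives $\chi=R^4(1+\Lambda)^3+O(R^3)$.
4. Apply $S_1(4R)$ and $S_2(R^{-3})$. This gives $\omega=4R(3+3\Lambda+\Lambda^2)+O(1)$ and $w=R(1+\Lambda)^3+O(1)$.
5. Apply $S_3(R^4)$.

Letting first $\tau\to0$ and then $R\to\infty$, we find that $R^{-5}D(\Lambda)$ converges locally uniformly to

$$\Lambda(1+\Lambda)^3+4(3+3\Lambda+\Lambda^2)=\Lambda^4+3\Lambda^3+7\Lambda^2+13\Lambda+12.$$

The third Hurwitz determinant of this polynomial is

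$$3\cdot7\cdot13-13^2-3^2\cdot12=-4<0.$$

So it has a root with positive real part. By Rouché's theorem, so does $D$, for some fixed $R$ and $\tau$.

Finally, smooth $\phi$ by changing it on a subset of $[0,L]$ of small measure, keeping $\phi$ and $1/\phi$ uniformly bounded there. This changes $T$ by an arbitrarily small amount, so the zero persists. ∎

Put $\bar u_*(x)=\int_x^\infty\phi$, and define $f_*$ by $f_*(\bar u_*)=-\phi$. This function is linear near both ends of its interval, so it extends to an element of $C_c^\infty(\mathbb R)$. It satisfies $f_*'(\bar u_*)=\alpha$. Define

$$f(u)=\sum_{j\ge1}\delta_j\epsilon_jf_*\big((u-2^{-j})/\epsilon_j\big).$$

Choose $\epsilon_j>0$ so small that the $j$th term is supported within $2^{-j-2}$ of $2^{-j}$, and choose $0<\delta_j\le\epsilon_j^j$. Then $f\in C^\infty$ and $f'(0)=0$. The functions

$$(u,v)=\big(2^{-j}+\epsilon_j\bar u_*(\delta_jx),\,0\big)$$

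are stationary Lax profiles of (5.2), and they tend uniformly to $0$.

Write $\delta=\delta_j$. In the eigenvalue equations put $t=\delta x$, $\lambda=\delta^2\tau\Lambda$, $\xi=\delta^{3/2}\tau^{1/2}$ and $v=-i(\delta\tau)^{1/2}w$. They become

$$\ddot u-(\alpha u)^{\displaystyle\cdot}-\tau(\Lambda+\delta)u-\tau w=0,\qquad\dot w-(1-\delta\partial_t)^{-1}\big(u-\delta\tau(\Lambda+\delta)w\big)=0.$$

We have $(1-\delta\partial_t)^{-1}\to I$ in norm from $H^1$ to $L^2$. So the left sides converge in norm as operators $H^2\times H^1\to L^2\times L^2$.

At $\delta=0$ we have $u=\dot w$, and the first equation is the derivative of (1.4). The limiting operator is thus Fredholm of index zero, and it has a kernel exactly at the zeros of $D$. Lemmas 5.2 and 5.3 give an unstable eigenvalue for all large $j$.

### 5.2. Failure of (M)

Take $\Psi^1=u^3/6+v^2/2$ and $\Psi^2=u^2v/2$. Then (H2), (E) and (G) hold, but $k\equiv0$. Consider the Burgers profile with $v=0$, $u_-=3\epsilon$, $u_+=-\epsilon$ and $s=\epsilon$. It is a transverse Lax connection, and the system is strictly hyperbolic at both end states.

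In this situation, Zumbrun and Serre [ZS] proved that an isolated zero $\lambda$ of the inviscid Lopatinski determinant, with $\operatorname{Re}\lambda>0$, implies unstable eigenvalues of the profile at small frequencies.

All characteristics on the left enter the shock. So the determinant vanishes exactly when

$$g=\lambda[U]+i\xi[f^2]=[u]\,(\lambda,\ i\epsilon\xi)^t$$

lies in the one-dimensional stable subspace of

$$-(\lambda+i\xi Df^2_+)(Df^1_+-s)^{-1}=-\begin{pmatrix}\lambda&-i\epsilon\xi\\-i\epsilon\xi&\lambda\end{pmatrix}\begin{pmatrix}-1/(2\epsilon)&0\\0&1/(1-\epsilon)\end{pmatrix}.$$

For $\lambda=\epsilon^{3/2}|\xi|$, multiplication shows that $g$ is an eigenvector, with eigenvalue

$$-\lambda\Big(\frac1{2\epsilon}+\frac1{1-\epsilon}\Big)<0.$$

This zero is isolated, because the determinant is analytic in $\lambda$, homogeneous, and nonzero for $\xi=0$. So the profile is unstable for every small $\epsilon$.

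### 5.3. Failure of (E)

Let $U=(u,v,\psi)$, with $\psi\in\mathbb C^2\cong\mathbb R^4$. Put

$$\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad K=\begin{pmatrix}1&i\\-i&-1\end{pmatrix},\qquad T(u)=e^{-iuK}.$$

Define the Hermitian matrices $C_1=T\sigma_3T^{-1}$ and $C_2=T\sigma_1T^{-1}$, and set

$$\Psi^1=\frac{u^3}6+\frac{v^2}2+\frac12\langle C_1(u)\psi,\psi\rangle,\qquad\Psi^2=uv+\frac12\langle C_2(u)\psi,\psi\rangle.$$

The eigenvalues of $A$ are $-1,-1,0,1,1,1$. Conditions (H2), (G) and (M) hold, with $k(\xi)=\xi^2$. All the hypotheses of [PZ, Theorem 5.2] hold as well.

Fix a small $\epsilon$, and take the stationary Burgers profile with $u_\pm=\mp\epsilon/2$ and $v=\psi=0$. The linearized equation for $\psi$ decouples:

$$\lambda\psi+(C_1(\bar u)\psi)'+i\xi C_2(\bar u)\psi=\psi''-\xi^2\psi.$$

A $\mathbb C^2$-valued solution gives the eigenfunction $(\psi,-i\psi)$ of the real system.

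Put $(\lambda,\xi)=\delta(\Lambda,1)$, $t=\delta x$ and $F=C_1\psi-\psi'$. The equation becomes

$$\dot F+(\Lambda+\delta+iC_2)(C_1-\delta\partial_t)^{-1}F=0. \tag{5.4}$$

Since $C_1=\sigma_3+O(\epsilon)$, the inverse is bounded on $L^2$ uniformly in $\delta$. Moreover,

$$(C_1-\delta\partial_t)^{-1}F-C_1^{-1}F=(C_1-\delta\partial_t)^{-1}\,\delta\partial_t(C_1^{-1}F).$$

The right side is $O(\delta^{1/2})\|F\|_{H^1}$ in $L^2$. The coefficients $C_j(\bar u(t/\delta))$ are within $O(\delta^{1/2})$ in $L^2$ of their piecewise constant limits. So (5.4) converges, in norm from $H^1$ to $L^2$, to

$$\dot F+T(u_\pm)(\Lambda+i\sigma_1)\sigma_3T(u_\pm)^{-1}F=0,\qquad t\gtrless0.$$

For $\operatorname{Re}\Lambda>0$ the limiting operator is Fredholm of index zero.

The function $m=i/(\Lambda+\sqrt{\Lambda^2+1})$ maps the right half-plane conformally onto the upper half of the unit disc. The solutions decaying at $+\infty$ and at $-\infty$ have the directions $T(u_+)(1,m)^t$ and $T(u_-)(m,1)^t$, respectively. Hence there is a kernel exactly when

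$$0=\det\Big(e^{i\epsilon K}\binom1m,\binom m1\Big)=1-m^2+2i\epsilon(1+i)+O(\epsilon^2+\epsilon|m-1|).$$

This equation has a simple root $m=1+\epsilon(-1+i)+O(\epsilon^2)$, which lies in the half-disc. It corresponds to $\Lambda=i+\epsilon^2+O(\epsilon^3)$. Lemma 5.2 gives an unstable eigenvalue for all small $\delta$. This completes the proof of Theorem 5.1. ∎

**Remark 5.4.** Theorem 5.1 shows that no hypothesis among (E), (G), (M) can simply be deleted. It does not say that they are necessary for each individual system. We have not characterized the stable intermediate shocks.
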